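\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\mm}{\mathbf m}
\newcommand{\bN}{\mathbf N}
\newcommand{\bP}{\mathbf P}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Recovery of a general anisotropic stiffness tensor and the density of mass
across a smooth interface from the elastic reflection operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
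\maketitle

\begin{abstract}
We prove that the reflection operator of a smooth, possibly curved interface determines
the density and the whole stiffness tensor on the far side of the interface, with all their
normal derivatives, once the near side is known. Both media are arbitrary strongly elliptic
solids, in any dimension $d\ge2$. No material symmetry or genericity is assumed.
An arbitrarily narrow cone of incidence directions suffices. In three dimensions so do
22 generic directions, and they give the interface values with Lipschitz stability.
The same argument recovers the full boundary jet from the dynamic Dirichlet-to-Neumann map
and gives uniqueness for piecewise analytic anisotropic media.
\end{abstract}

\section{Introduction}

We study what reflected elastic waves reveal about the material behind an interface.
Let a smooth hypersurface $\Gamma$ separate a known solid $\Omega_-$ from an unknown solid
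$\Omega_+$. At high frequency, the trace on $\Gamma$ of a reflected wave is obtained from
that of the incident wave by a matrix pseudodifferential operator $R$ of order zero, the
reflection operator. Bhattacharyya, de Hoop, Katsnelson and Uhlmann \cite{BHKU1} proved that,
for isotropic media in three dimensions, the full symbol of $R$ determines the jets at
$\Gamma$ of the two wave speeds and the density in $\Omega_+$. Their theorem is a step in the
recovery of piecewise smooth isotropic media in \cite{BHKU2}, and an acoustic-gravitational
version appears in \cite{BHK}. They left the anisotropic case for later work. We settle that
case here. In three dimensions the three unknown functions become twenty-two, and all of
their jets are determined.

The nearest anisotropic results concern boundary determination from the dynamic
Dirichlet-to-Neumann (DN) map, which Rachele \cite{Ra} established for isotropic media.
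De Hoop, Nakamura and Zhai \cite{HNZ2} treated transversely isotropic media with a known axis
and orthorhombic media with known symmetry planes. Tensors without symmetry were recovered in
\cite{CNO,HNZ2}, after the static result \cite{CHN}, provided that they are piecewise constant
and the interfaces have curved parts. Most recently Ilmavirta, Salo, Schl\"uter and Windisch
\cite[Theorem 1.1]{ISSW} proved that two smooth media with the same DN map agree at a boundary
point if the \emph{pair} of their values there lies in a certain open dense set. The
exceptional set is not explicit, and normal derivatives are left open in that paper.
Theorem \ref{t:DN} below removes the exceptional set and recovers all derivatives.

A simple example shows where the difficulty lies. For the scalar equation
$\rho\,\p_t^2u=a\Delta_yu+b\,\p_z^2u$ with constant coefficients in $z>0$, reflection at $z=0$
depends on the medium only through
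\[
 \sqrt{b\rho\,\tau^2-ab\,|\eta|^2},
\]
where $\tau$ is the frequency and $\eta$ the tangential wave vector. No choice of angles
separates $\rho$, $a$ and $b$, because stretching the $z$ axis leaves the data unchanged.
Thus the anisotropic scalar analogue of our theorem is false. A proof for elasticity has to use
the symmetry of the stress tensor, which such changes of variables do not respect.

Our proof starts from the algebraic Riccati equation for the surface impedance
\cite{Bi,FM}. Once the impedance is known, this equation is linear in the blocks of the Stroh
matrix, and the symmetry of stress imposes affine constraints on these blocks (see \cite{Ti}).
The nonlinear problem for the interface values, and the problem for each normal derivative,
therefore reduce to the injectivity of one linear map. The main new step is
Proposition \ref{p:key}, which shows that this map is injective for every medium.
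The other tools are known. They are the theory of the impedance and of spectral factorization
\cite{LB,GLR,Ha}, Taylor's decoupling of first order systems \cite{Ta}, the symbol recursion
used in \cite{LU,HNZ1}, and the use of imaginary frequencies for the dynamic DN map
\cite{HNZ1,HNZ2}. We never separate individual wave modes, so crossings of wave speeds cause
no difficulty.

\subsection{Basic notation and definitions}

Let $d\ge2$. Repeated indices are summed. A \emph{medium} is a pair $(\rho,C)$ of real smooth
fields with $\rho>0$ and $C_{ijkl}=C_{jikl}=C_{klij}$. For vectors $a,b$ let $C(a,b)$ be the
matrix with entries $C(a,b)_{ik}=C_{ijkl}a_jb_l$. The symmetries say that
\begin{equation}\label{e:sym}
 C(a,b)^T=C(b,a),\qquad C(a,b)c=C(a,c)b .
\end{equation}
All media are assumed \emph{strongly elliptic}: $C(a,a)>0$ for real $a\neq0$. This is weaker
than \emph{strong convexity}, which requires $C_{ijkl}\varepsilon_{ij}\varepsilon_{kl}>0$ for
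real symmetric $\varepsilon\ne0$. A medium has
\[
 K=1+\tfrac12q(q+1),\qquad q=\tfrac12d(d+1),
\]
independent components, so $K=22$ for $d=3$. The elastic wave equation is
\begin{equation}\label{e:wave}
 (Qu)_i:=\rho\,\p_t^2u_i-\p_{x_j}(C_{ijkl}\p_{x_l}u_k)=0 .
\end{equation}

The interface $\Gamma$ is known, and $\nu$ is its unit normal pointing into $\Omega_+$.
We call $\Omega_-$ the upper side and $\Omega_+$ the lower side. The media
$(\rho^{(\pm)},C^{(\pm)})$ are smooth up to $\Gamma$. The displacement $u$ and the traction
$C(\nu,\nabla)u$ are continuous across $\Gamma$.

We work in normal coordinates $x=X(y)+z\nu(y)$, where $X$ parametrizes a piece of $\Gamma$,
and we keep the Cartesian components of $u$. With $\theta^\alpha=\nabla_xy_\alpha$, a covector
$\eta\in\R^{d-1}$ is identified with $\xi=\eta_\alpha\theta^\alpha\in\nu^\perp$. Symbols refer to
the phase $-t\tau+y\cdot\eta$. A point $(y,\tau,\eta)$ with $\tau>0$ is \emph{hyperbolic} for a
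medium if
\begin{equation}\label{e:hyp}
 \rho\tau^2I-C(\xi+\zeta_0\nu,\xi+\zeta_0\nu)>0\quad\text{for some }\zeta_0\in\R .
\end{equation}
We write $\cH_\pm$ for the hyperbolic sets of the two sides at $z=0$. They are open and conic,
and they contain the directions $\eta=0$ of normal incidence. For a strongly convex isotropic
medium, \eqref{e:hyp} is the usual condition $c_P|\xi|<\tau$.

The operator $R$ is constructed on $\cH_-\cap\cH_+$ in Section \ref{s:R}. For isotropic media
it is the operator of \cite{BHKU1}. Its symbol is independent of $t$ and has an expansion
$\sum_{j\ge0}r_{-j}(y,\tau,\eta)$, with $r_{-j}$ homogeneous of degree $-j$. A tilde marks the
objects obtained by changing the lower medium while keeping the upper one.

\subsection{Statement of the theorems}

\subsubsection*{Reflection data}

\begin{theorem}\label{t:main}
Let $\cU$ be an open subset of $\cH_-\cap\cH_+\cap\widetilde\cH_+$ and let $\Gamma_0$ be its
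projection to $\Gamma$. For every $k\ge0$ the following are equivalent:
\begin{enumerate}
\item[(i)] $r_{-j}=\tilde r_{-j}$ on $\cU$ for $0\le j\le k$;
\item[(ii)] $\p_\nu^j\rho^{(+)}=\p_\nu^j\tilde\rho^{(+)}$ and
$\p_\nu^jC^{(+)}=\p_\nu^j\tilde C^{(+)}$ on $\Gamma_0$ for $0\le j\le k$.
\end{enumerate}
In particular, if $R-\tilde R$ is microlocally smoothing on $\cU$, then the two lower media
agree to infinite order on $\Gamma_0$.
\end{theorem}

Finitely many directions of incidence are already enough.

\begin{theorem}\label{t:finite}
Fix $(\rho^{(\pm)},C^{(\pm)})$ and a point $y_0$. Among the $K$-tuples of covectors
$\omega_l=(\tau_l,\eta_l)$ with $(y_0,\omega_l)\in\cH_-\cap\cH_+$ there is an open dense set with
the following property. For each tuple in it there are a neighborhood $Y_0$ of $y_0$ and
constants $\epsilon_0,c>0$ such that, for every second lower medium with
$Y_0\times\{\omega_1,\dots,\omega_K\}\subset\widetilde\cH_+$:
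\begin{enumerate}
\item[(a)] if $r_{-j}(y,\omega_l)=\tilde r_{-j}(y,\omega_l)$ for $y\in Y_0$, $1\le l\le K$ and
$0\le j\le k$, then the lower media have the same normal derivatives of orders $0,\dots,k$ on
$Y_0$;
\item[(b)] if $\epsilon:=\max_l|r_0(y_0,\omega_l)-\tilde r_0(y_0,\omega_l)|\le\epsilon_0$, then
\[
 |\rho^{(+)}-\tilde\rho^{(+)}|+|C^{(+)}-\tilde C^{(+)}|\le c\,\epsilon\quad\text{at }y_0 .
\]
\end{enumerate}
\end{theorem}

\begin{rem}
Only the directions in Theorem \ref{t:finite} are generic. The media are arbitrary, the second
is not assumed close to the first, and the same directions serve for all $k$. The proofs give a
reconstruction by linear algebra; see Remark \ref{r:rec}. Both theorems fail if $C(a,a)>0$ is
relaxed to $C(a,a)\ge0$; see Remark \ref{r:sharp}.
\end{rem}

\subsubsection*{Boundary data}

Let $\Omega\subset\R^d$ be a bounded domain with smooth boundary, let $\Sigma\subset\p\Omega$ be
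open and nonempty, and let $0<T_0\le\infty$. For $f\in C_c^\infty((0,T_0)\times\Sigma)$, solve
\eqref{e:wave} in $(0,T_0)\times\Omega$ with Dirichlet data $f$ and zero initial data. The local
DN map $\mathcal D$ sends $f$ to the outward traction on $(0,T_0)\times\Sigma$.

\begin{theorem}\label{t:DN}
Let $(\rho,C)$ and $(\tilde\rho,\tilde C)$ be smooth, strongly elliptic media on
$\overline\Omega$. If $\mathcal D=\widetilde{\mathcal D}$ for some $T_0>0$, then the two media
agree to infinite order on $\Sigma$. If they are real analytic near $\overline\Omega$, they
agree in $\Omega$.
\end{theorem}

For the last theorem, let $\Omega_1,\dots,\Omega_m$ be disjoint connected open subsets of
$\Omega$ whose union has full measure. Assume that $\Omega_1$ contains a one-sided neighborhood
of $\Sigma$. Assume also that for each $b\ge2$ there are an index $a<b$ and a ball in $\Omega$
which a smooth hypersurface $F_b$ divides into a part of $\Omega_a$ and a part of $\Omega_b$.
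The faces $F_b$ may be flat.

\begin{theorem}\label{t:pw}
Suppose that on each $\Omega_a$ both $(\rho,C)$ and $(\tilde\rho,\tilde C)$ are restrictions of
strongly convex media that are real analytic near $\overline{\Omega_a}$. If
$\mathcal D=\widetilde{\mathcal D}$ with $T_0=\infty$, then $(\rho,C)=(\tilde\rho,\tilde C)$ on
every $\Omega_a$.
\end{theorem}

Interior uniqueness for anisotropic media that are merely smooth is not addressed here.
Theorems \ref{t:main} and \ref{t:finite} are proved in Section \ref{s:elastic}, and
Theorems \ref{t:DN} and \ref{t:pw} in Section \ref{s:bd}. Two lemmas of a standard nature are
proved in Appendix \ref{s:app}.

\section{Elastic waves and proof of Theorems \ref{t:main} and \ref{t:finite}}\label{s:elastic}

\subsubsection*{Summary of the proof}

We first replace $(\rho,C)$ by equivalent variables $\mm$ and introduce the impedance $Z$.
They satisfy an equation $\cL_Z\mm=0$ that is linear in $\mm$. Next we express $R$ through an
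operator with principal symbol $Z$. We then show that $\cL_Z$ is injective on differences of
media, by continuing the data analytically to imaginary frequencies and comparing normal
incidence with the static limit. Finally we show that $r_{-k}$ depends on $\p_z^k\mm$ through
$\cL_Z$ followed by invertible maps. Curved interfaces are included from the start.

\subsection{Stroh variables and the impedance}

In this subsection $\rho$, $C$ and $\nu$ are frozen. Put $M=C(\nu,\nu)$ and, for
$\xi,\xi'\in\nu^\perp$,
\[
 W=M^{-1},\qquad N(\xi)=WC(\nu,\xi),\qquad
 P(\xi,\xi')=C(\xi,\xi')-C(\xi,\nu)WC(\nu,\xi').
\]
The quadruple $\mm=(W,N,P,\rho)$ determines the medium, since
\begin{equation}\label{e:inv}
 C(\nu,\nu)=W^{-1},\quad C(\nu,\xi)=W^{-1}N(\xi),\quad
 C(\xi,\xi')=P(\xi,\xi')+N(\xi)^TW^{-1}N(\xi').
\end{equation}
From \eqref{e:sym} we get $W^T=W$, $P(\xi,\xi')^T=P(\xi',\xi)$, and
\begin{equation}\label{e:constr}
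 N(\xi)\nu=\xi,\quad N(\xi)\xi'=N(\xi')\xi,\quad
 P(\xi,\xi')\nu=0,\quad P(\xi,\xi')\xi''=P(\xi,\xi'')\xi' .
\end{equation}
Hence any difference $\mm-\tilde\mm$ lies in the real vector space $\cV$ of quadruples
$(w,n,p,\varrho)$ of the following kind. The matrix $w$ is real and symmetric, $\varrho\in\R$,
the real matrix $n(\xi)$ is linear in $\xi$, the real matrix $p(\xi,\xi')=p(\xi',\xi)^T$ is
bilinear, and
\begin{equation}\label{e:V}
 n(\xi)\nu=0,\quad n(\xi)\xi'=n(\xi')\xi,\quad
 p(\xi,\xi')\nu=0,\quad p(\xi,\xi')\xi''=p(\xi,\xi'')\xi' .
\end{equation}
Thus $n$ is a symmetric bilinear map from $\nu^\perp$ to $\R^d$, and $p$ is a tensor on
$\nu^\perp$ with the symmetries of a stiffness tensor. Counting components gives $\dim\cV=K$;
for $d=3$ the count is $6+9+6+1$.

We abbreviate $N=N(\xi)$ and $P=P(\xi,\xi)$. The field $e^{i(\xi\cdot x-\tau t)}u(z)$, with
$z=x\cdot\nu$, solves the frozen equation exactly when $L(-i\p_z)u=0$, where
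\[
 L(\zeta)=C(\xi+\zeta\nu,\xi+\zeta\nu)-\rho\tau^2I=(\zeta+N^T)M(\zeta+N)+P-\rho\tau^2I .
\]
Let $\cH$ be the set of $(\tau,\xi)$ with $\tau>0$ that satisfy \eqref{e:hyp}, and let
\[
 \cE=\{(\tau,\xi):\Im\tau>0,\ \xi\in\nu^\perp\}\cup\{(0,\xi):0\ne\xi\in\nu^\perp\}.
\]
On $\cE$ we call a root $\zeta$ of $\det L$ \emph{downgoing} if $\Im\zeta>0$ and \emph{upgoing}
if $\Im\zeta<0$. On $\cH$ we call it downgoing if $\zeta>\zeta_0$ and upgoing if
$\zeta<\zeta_0$. The admissible $\zeta_0$ in \eqref{e:hyp} form an interval free of roots, so the
choice of $\zeta_0$ is immaterial.

\begin{lemma}\label{l:Z}
At each point of $\cE\cup\cH$ there are $d$ downgoing and $d$ upgoing roots, counted with
multiplicity. The solutions of $L(-i\p_z)u=0$ belonging to the downgoing roots are $e^{izA}f$,
$f\in\mathbb C^d$, for a matrix $A$ whose eigenvalues are these roots. The impedance
\[
 Z(\tau,\xi)=-iM(A+N)
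\]
has the following properties.
\begin{enumerate}
\item[(i)] It is positively homogeneous of degree one. Near each point of $\cE\cup\cH$ it is the
restriction of a holomorphic function of $(\tau,\xi)$ that depends smoothly on $(\rho,C,\nu)$.
\item[(ii)] $Z(is,\xi)$ is Hermitian for $s\ge0$, $(s,\xi)\ne0$. Moreover $Z(is,0)=sZ_0$ with
$Z_0=(\rho M)^{1/2}$.
\item[(iii)] $Z(0,\xi)\nu\neq0$ for $\xi\ne0$.
\item[(iv)] On $\cH$ the matrix $iZ$ is real and has positive definite symmetric part. If
$A^\uparrow$ and $Z^\uparrow$ are formed in the same way from the upgoing roots, then they are
smooth on $\cH$, and $iZ^\uparrow$ is real and has negative definite symmetric part.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{s:app}. The wave $e^{izA}f$ has traction $-Zf$ at $z=0$. On $\cH$
its mean energy flux in the direction $\nu$ is $\frac\tau2\Re(f^*iZf)$. By (iv), downgoing waves
are therefore those that carry energy towards increasing $z$.

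That $e^{izA}f$ is a solution for all $f$ means
$M(A+N)A+N^TM(A+N)+P-\rho\tau^2I=0$. Since $A=iWZ-N$, this is the Riccati equation
\begin{equation}\label{e:ric}
 \cL_Z\mm=0,\qquad
 \cL_Z(w,n,p,\varrho):=ZwZ+i\big(Zn(\xi)-n(\xi)^TZ\big)-p(\xi,\xi)+\varrho\tau^2I .
\end{equation}
It follows that $L(\zeta)=(\zeta-B)M(\zeta-A)$ with $B=-iZW-N^T$. So the eigenvalues of $B$ are
the upgoing roots, and $A$ and $B$ have disjoint spectra. Consequently the linear map on matrices
\begin{equation}\label{e:S}
 \cS X:=X(WZ+iN)+(ZW-iN^T)X=i(BX-XA)
\end{equation}
is invertible. On $\cH$, both \eqref{e:ric} and the invertibility of \eqref{e:S} also hold with
$Z^\uparrow$ in place of $Z$.

\subsection{Derivation of the reflection operator}\label{s:R}

Write $dx=J\,dy\,dz$. The function $J$ is smooth, positive and determined by $\Gamma$, so
recovering the $k$-jet of $(\rho,C)$ is the same as recovering that of $(J\rho,JC)$.
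Whenever we compute in normal coordinates, we absorb $J$ into $\rho$ and $C$, and we let
$\mm(y,z)$ be the Stroh variables of the result with respect to $\nu(y)$. This does not change
the hyperbolic sets. Note that $\nu$, and hence $\cV$, is independent of $z$.

Since $\nabla_x=\nu\p_z+\theta^\alpha\p_\alpha$, where $\p_\alpha=\p_{y_\alpha}$, equation
\eqref{e:wave} becomes
\[
 \rho\,\p_t^2u=\p_z\sigma+\p_\alpha\big(C(\theta^\alpha,\nu)\p_zu
 +C(\theta^\alpha,\theta^\beta)\p_\beta u\big),\qquad
 \sigma:=M\p_zu+C(\nu,\theta^\beta)\p_\beta u .
\]
Here $\sigma$ is $J$ times the traction on the level sets of $z$. Solving for $\p_zu$ gives
\begin{equation}\label{e:sys}
 \p_zu=W\sigma-\bN u,\qquad \p_z\sigma=\rho\,\p_t^2u-\bN'\sigma+\bP u,
\end{equation}
with the tangential operators
\[
 \bN=N(\theta^\alpha)\p_\alpha,\qquad \bN'=\p_\alpha\circ N(\theta^\alpha)^T,\qquad
 \bP=-\p_\alpha\circ P(\theta^\alpha,\theta^\beta)\p_\beta .
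\]
A relation $\sigma=-\Lambda(z)u$ is preserved by \eqref{e:sys} provided that
\begin{equation}\label{e:Ric}
 \p_z\Lambda=\Lambda W\Lambda+\Lambda\bN-\bN'\Lambda-\bP-\rho\,\p_t^2 .
\end{equation}

We solve \eqref{e:Ric} in formal symbols
$\Lambda\sim\sum_{j\ge0}\lambda_{1-j}(y,z,\tau,\eta)$, with $\lambda_{1-j}$ homogeneous of degree
$1-j$. Nothing depends on $t$, so the product of symbols $a$ and $b$ is
$\sum_\gamma\frac1{\gamma!}\p_\eta^\gamma a\,D_y^\gamma b$, where $D_y=-i\p_y$. This makes sense
for $\Im\tau>0$ as well as on the hyperbolic set. The part of \eqref{e:Ric} of degree two is
\eqref{e:ric}, and we take $\lambda_1=Z$. For $j\ge1$, the part of degree $2-j$ prescribes
$\cS\lambda_{1-j}$ in terms of $\lambda_1,\dots,\lambda_{2-j}$. Hence there is a unique formal
solution $\Lambda$ with principal symbol $Z$. On the hyperbolic set there is likewise a unique
formal solution $\Lambda^\uparrow$ with principal symbol $Z^\uparrow$.

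On the hyperbolic set these symbols define pseudodifferential operators in $(t,y)$, microlocally
and modulo smoothing operators. By Lemma \ref{l:Z}(iv), $\Lambda-\Lambda^\uparrow$ is elliptic,
so we may substitute
\[
 u=u^\downarrow+u^\uparrow,\qquad \sigma=-\Lambda u^\downarrow-\Lambda^\uparrow u^\uparrow .
\]
By \eqref{e:Ric}, this splits \eqref{e:sys} into
$\p_zu^\downarrow=-(W\Lambda+\bN)u^\downarrow$ and
$\p_zu^\uparrow=-(W\Lambda^\uparrow+\bN)u^\uparrow$, whose right sides have principal symbols
$iA$ and $iA^\uparrow$. This is the decoupling of \cite{Ta}. The first equation carries the
downgoing roots and the second the upgoing ones. Downgoing waves are those with $u^\uparrow$
microlocally smooth, and upgoing waves those with $u^\downarrow$ microlocally smooth.
In an isotropic medium they are the geometric optics solutions whose phases satisfy
$\p_z\phi>0$ and $\p_z\phi<0$, respectively.

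Let $\Lambda_I$ and $\Lambda_R$ be the values at $z=0$ of $\Lambda$ and $\Lambda^\uparrow$ for the
upper medium. Let $\Lambda_T$ be the value at $z=0$ of $\Lambda$ for the lower medium. Denote
their principal symbols by $Z_I,Z_R,Z_T$. The incident and transmitted waves are downgoing and
the reflected wave is upgoing. If their traces are $f$, $Tf$ and $Rf$, respectively, then the
transmission conditions read
\[
 I+R=T,\qquad \Lambda_I+\Lambda_RR=\Lambda_TT .
\]
By Lemma \ref{l:Z}(iv), both $Z_T-Z_R$ and $Z_I-Z_R$ are invertible on $\cH_-\cap\cH_+$.
The transmission conditions thus have the unique solution
\begin{equation}\label{e:R}
 I+R=T=(\Lambda_T-\Lambda_R)^{-1}(\Lambda_I-\Lambda_R),
\end{equation}
and $I+R$ is elliptic. Taking principal symbols, we find
\begin{equation}\label{e:ZT}
 Z_T=Z_R+(Z_I-Z_R)(I+r_0)^{-1}.
\end{equation}
For two lower media, \eqref{e:R} gives
\begin{equation}\label{e:Rdiff}
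 (\tilde\Lambda_T-\Lambda_R)(R-\tilde R)=-(\Lambda_T-\tilde\Lambda_T)(I+R).
\end{equation}

\subsection{Parameters at the interface}

We freeze the coefficients again. Call a set $U\subset\cE\cup\cH$ \emph{determining} for the
medium if the only $v\in\cV$ with $\cL_Zv=0$ at all points of $U$ is $v=0$.

\begin{prop}\label{p:key}
For every strongly elliptic medium, the set $\{(is,\xi):s>0,\ \xi\in\nu^\perp\}$ is determining.
So is every nonempty open subset of $\cH$.
\end{prop}

\begin{proof}
Suppose that $\cL_Zv=0$ on a nonempty open subset of $\cH$. For $\xi$ in an open set, the
function $\tau\mapsto\cL_Zv$ is holomorphic in the upper half plane and, by
Lemma \ref{l:Z}(i), extends holomorphically across a real interval on which it vanishes.
So it vanishes for $\Im\tau>0$. For each such $\tau$ it is real analytic in $\xi\in\nu^\perp$,
and so it vanishes for all $\xi$. The second assertion therefore follows from the first.

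Let $v=(w,n,p,\varrho)\in\cV$ satisfy
\begin{equation}\label{e:ker}
 ZwZ+i\big(Zn(\xi)-n(\xi)^TZ\big)=p(\xi,\xi)+\varrho s^2I,\qquad Z=Z(is,\xi),
\end{equation}
for all $s>0$ and $\xi\in\nu^\perp$. By continuity, \eqref{e:ker} also holds for $s=0$,
$\xi\ne0$.

\smallskip
\emph{Step 1: a sign in the static limit.}
For $\xi\ne0$ put $g(\xi)=Z(0,\xi)\nu$, which is nonzero by Lemma \ref{l:Z}(iii). Since
$Z(0,\xi)$ is Hermitian, $\nu^TZ(0,\xi)=g^*$ and $\nu^Tg$ is real. Multiply \eqref{e:ric} at
$\tau=0$ by $\nu^T$ on the left and by $\nu$ on the right. Using $N\nu=\xi$ and $P\nu=0$, we get
$g^*Wg+i(g^*\xi-\xi^Tg)=0$. That is,
\begin{equation}\label{e:sign}
 -2\Im\big(\xi^Tg(\xi)\big)=g(\xi)^*Wg(\xi)>0\qquad(\xi\ne0).
\end{equation}

\smallskip
\emph{Step 2: $\varrho=0$ and $w=0$.}
At $\xi=0$, equation \eqref{e:ker} says that $Z_0wZ_0=\varrho I$. Hence $w=(\varrho/\rho)W$.
Now take $s=0$ and $\xi\ne0$, and multiply \eqref{e:ker} by $\nu^T$ and $\nu$. The terms with $n$
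and $p$ drop out by \eqref{e:V}, and we are left with $(\varrho/\rho)\,g^*Wg=0$. Thus $\varrho=0$
and $w=0$.

\smallskip
\emph{Step 3: $n=0$.}
Equation \eqref{e:ker} has become
\begin{equation}\label{e:ker2}
 i\big(Zn(\xi)-n(\xi)^TZ\big)=p(\xi,\xi).
\end{equation}
Applying it to $\nu$ at $s=0$ gives
\begin{equation}\label{e:ng}
 n(\xi)^Tg(\xi)=0\qquad(\xi\ne0).
\end{equation}
Next divide \eqref{e:ker2} by $s$ and let $s\to\infty$. Since
$s^{-1}Z(is,\xi)=Z(i,\xi/s)\to Z_0$, the real matrix $Z_0n(\xi)$ is symmetric. Consider
\[
 \Theta(\xi,a,b)=b^TZ_0\,n(\xi)a,\qquad \xi\in\nu^\perp,\quad a,b\in\R^d .
\]
This form is symmetric in $(a,b)$. It vanishes for $a=\nu$ by \eqref{e:V}, and hence also for
$b=\nu$. For $a\in\nu^\perp$ it is symmetric in $(\xi,a)$, again by \eqref{e:V}. So its
restriction to $(\nu^\perp)^3$ is totally symmetric, and this restriction vanishes only if $n=0$.

Suppose that $n\neq0$. By polarization, the cubic form $\Theta(\xi,\xi,\xi)$ is not identically
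zero. For $\xi\in\nu^\perp$ let
\[
 \hat\xi=\xi-\frac{\nu^TZ_0\xi}{\nu^TZ_0\nu}\,\nu,\qquad\text{so that}\quad \nu^TZ_0\hat\xi=0 .
\]
The quadratic form $\hat\xi^TZ_0\hat\xi$ is positive definite on $\nu^\perp$. Choose $\xi$ that
maximizes the cubic form on the set $\hat\xi^TZ_0\hat\xi=1$. The maximum $\mu$ is positive,
because the cubic form is odd. The Lagrange condition at $\xi$ is
\[
 \Theta(\xi,\xi,b)=\mu\,\hat b^TZ_0\hat\xi=\mu\,b^TZ_0\hat\xi\qquad(b\in\nu^\perp).
\]
The two outer expressions also agree for $b=\nu$, where both vanish. Hence
$n(\xi)\xi=\mu\hat\xi$, and \eqref{e:ng} gives $\hat\xi^Tg(\xi)=0$. But $\hat\xi-\xi$ is a real
multiple of $\nu$, and $\nu^Tg(\xi)$ is real. So $\Im(\xi^Tg(\xi))=0$, which contradicts
\eqref{e:sign}. Thus $n=0$.

\smallskip
\emph{Step 4: $p=0$.}
By \eqref{e:ker2}, $p(\xi,\xi)=0$ for all $\xi$. Then the trilinear map $p(a,b)c$ on $\nu^\perp$
is antisymmetric in $(a,b)$ and, by \eqref{e:V}, symmetric in $(b,c)$. It changes sign under a
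cyclic permutation of its arguments. That permutation has order three, so the map is zero.
Together with $p(a,b)\nu=0$, this gives $p=0$.
\end{proof}

Since \eqref{e:ric} is linear in $\mm$, the proposition solves the nonlinear problem.

\begin{lemma}\label{l:zero}
If $Z=\tilde Z$ on a set that is determining for $(\rho,C)$, then
$(\rho,C)=(\tilde\rho,\tilde C)$.
\end{lemma}

\begin{proof}
On that set $\cL_Z(\mm-\tilde\mm)=\cL_Z\mm-\cL_{\tilde Z}\tilde\mm=0$. As $\mm-\tilde\mm\in\cV$,
we get $\mm=\tilde\mm$. Now use \eqref{e:inv}.
\end{proof}

\begin{lemma}\label{l:finite}
The tuples $(\omega_1,\dots,\omega_K)\in\cH^K$ for which $\{\omega_1,\dots,\omega_K\}$ is
determining form an open dense set.
\end{lemma}

\begin{proof}
Injectivity of a linear map on $\cV$ is an open condition. For density, let $U_1,\dots,U_K$ be
nonempty open subsets of $\cH$, and choose $\omega_l\in U_l$ successively. If the common kernel
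of $\cL_Z$ at $\omega_1,\dots,\omega_{l-1}$ contains some $v\ne0$, Proposition \ref{p:key} lets us
choose $\omega_l\in U_l$ at which $\cL_Zv\neq0$. So the dimension of the common kernel drops at
each step until it is zero. Since $\dim\cV=K$, it is zero after $K$ steps.
\end{proof}

\subsection{Recovery of the normal derivatives at the interface}

We return to variable coefficients in $z\ge0$. For fixed $y$, the passage from $(\rho,C)$ to $\mm$
and its inverse \eqref{e:inv} are smooth and independent of $z$. So two media have the same
normal derivatives of orders $0,\dots,k$ at $(y,0)$ exactly when $\mm$ and $\tilde\mm$ do.

\begin{lemma}\label{l:jet}
Let $k\ge1$, and suppose that $\mm-\tilde\mm=O(z^k)$ over an open set of $y$. Put
$v_k=\p_z^k(\mm-\tilde\mm)|_{z=0}\in\cV$. Over that set, at $z=0$ and at every covector that is
hyperbolic or has $\Im\tau>0$,
\begin{equation}\label{e:lamk}
 \lambda_{1-j}=\tilde\lambda_{1-j}\quad(0\le j<k),\qquad
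 \lambda_{1-k}-\tilde\lambda_{1-k}=-\cS^{-k-1}(\cL_Zv_k).
\end{equation}
On $\cH_-\cap\cH_+$ over that set, $r_{-j}=\tilde r_{-j}$ for $0\le j<k$, and
\begin{equation}\label{e:rk}
 r_{-k}-\tilde r_{-k}=(Z_T-Z_R)^{-1}\big[\cS^{-k-1}(\cL_{Z_T}v_k)\big](I+r_0).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Delta=\Lambda-\tilde\Lambda\sim\sum_jb_{1-j}$. Subtracting the two equations \eqref{e:Ric}
gives
\begin{equation}\label{e:Delta}
 \p_z\Delta=\Delta(W\Lambda+\bN)+(\tilde\Lambda W-\bN')\Delta+E,
\end{equation}
where
\[
 E=\tilde\Lambda(W-\tilde W)\tilde\Lambda+\tilde\Lambda(\bN-\tilde\bN)
 -(\bN'-\tilde\bN')\tilde\Lambda-(\bP-\tilde\bP)-(\rho-\tilde\rho)\p_t^2 .
\]
Products of symbols involve no $z$ derivatives. Hence every homogeneous term $e_{2-j}$ of $E$ is
$O(z^k)$, and the leading one is
\[
 e_2=\cL_{\tilde Z}(\mm-\tilde\mm)=\frac{z^k}{k!}\,\cL_Zv_k+O(z^{k+1}).
\]
Here and below, $\cL_Zv_k$ and $\cS$ are evaluated at $z=0$, where $Z=\tilde Z$. The map
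$\cS_zX=X(WZ+iN)+(\tilde ZW-iN^T)X$ equals $\cS+O(z)$, so it is invertible for small $z$.
We claim that
\begin{equation}\label{e:claim}
 b_{1-j}=-\frac{z^{k-j}}{(k-j)!}\,\cS^{-j-1}(\cL_Zv_k)+O(z^{k-j+1}),\qquad 0\le j\le k .
\end{equation}
The part of \eqref{e:Delta} of degree two is $0=\cS_zb_1+e_2$, which proves the case $j=0$.
For $1\le j\le k$, the part of degree $2-j$ is
\[
 \p_zb_{2-j}=\cS_zb_{1-j}+\ell_j+e_{2-j},
\]
where $\ell_j$ is linear in $b_1,\dots,b_{2-j}$ and their derivatives in $(y,\eta)$, with smooth
coefficients. By induction $\ell_j=O(z^{k-j+1})$. The same bound holds for $e_{2-j}$.
Therefore $b_{1-j}=\cS_z^{-1}\p_zb_{2-j}+O(z^{k-j+1})$, and \eqref{e:claim} follows.

Setting $z=0$ in \eqref{e:claim} gives \eqref{e:lamk}. Thus $\Lambda_T-\tilde\Lambda_T$ has order
$1-k$. By \eqref{e:Rdiff}, $R-\tilde R$ has order $-k$, and its term of degree $-k$ is
\eqref{e:rk}.
\end{proof}

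\begin{proof}[Proof of Theorem \ref{t:main}]
Assume (i). For each $y\in\Gamma_0$, the fiber of $\cU$ over $y$ is determining for the lower
medium, by Proposition \ref{p:key}. On this fiber $Z_T=\tilde Z_T$ by \eqref{e:ZT}. So
$\mm=\tilde\mm$ on $\Gamma_0$ by Lemma \ref{l:zero}. Suppose inductively that
$\mm-\tilde\mm=O(z^j)$ over the open set $\Gamma_0$, where $1\le j\le k$. Since
$r_{-j}=\tilde r_{-j}$ on $\cU$, formula \eqref{e:rk} gives $\cL_{Z_T}v_j=0$ on each fiber.
Hence $v_j=0$ and $\mm-\tilde\mm=O(z^{j+1})$. This proves (ii). Conversely, (ii) implies (i) by
Lemma \ref{l:jet} with $k+1$ in place of $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:finite}]
We take the tuples that are determining for the lower medium at $y_0$. They form an open dense
set by Lemma \ref{l:finite}. The space $\cV$ and the maps $\cL_{Z_T}$ vary continuously with $y$.
So such a tuple stays in $\cH_-\cap\cH_+$, and stays determining, for $y$ in a neighborhood $Y_0$
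of $y_0$. The preceding proof used only that the fibers over an open subset of $\Gamma$ are
determining. It therefore gives (a).

For (b) we work at $y_0$, and all constants are independent of the second medium. If $\epsilon_0$
is small, \eqref{e:ZT} gives $|Z_T-\tilde Z_T|\le c_1\epsilon$ at each $\omega_l$. After
decreasing $\epsilon_0$, we then have $|v|\le c_2\max_l|\cL_{\tilde Z_T(\omega_l)}v|$ for all
$v\in\cV$, since a bound of this kind holds for $Z_T$. By \eqref{e:ric}, at each $\omega_l$,
\[
 \cL_{\tilde Z_T}(\mm-\tilde\mm)=\cL_{\tilde Z_T}\mm=(\cL_{\tilde Z_T}-\cL_{Z_T})\mm=O(\epsilon).
\]
Hence $|\mm-\tilde\mm|\le c_3\epsilon$. The map \eqref{e:inv} is Lipschitz near $\mm$, and (b)
follows for $\epsilon_0$ small enough.
\end{proof}

\begin{rem}\label{r:rec}
The proofs are constructive. Formula \eqref{e:ZT} gives $Z_T$ on a determining set. Then $\mm$ is
the unique solution of the linear system $\cL_{Z_T}\mm=0$ in the affine space defined by
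\eqref{e:constr} and the symmetries of $W$ and $P$. Once the derivatives of order below $k$ are
known, choose any comparison medium with these derivatives and compute its $\tilde r_{-k}$.
Then \eqref{e:rk} is a uniquely solvable linear system for $v_k$.
\end{rem}

\begin{rem}\label{r:sharp}
Let $d=2$, let $\Gamma$ be flat with $\nu=e_2$, and take a homogeneous lower medium with
\[
 C_{ijkl}\varepsilon_{ij}\varepsilon_{kl}
 =\beta\big((\varepsilon_{11}+\varepsilon_{22})^2+4\varepsilon_{12}^2\big),\qquad \beta>0.
\]
Then $C(a,a)\ge0$, and $C(a,a)$ is singular only for $a_1=\pm a_2$. Here $M=\beta I$,
$N=\xi_1\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $P=0$. The construction of
$R$ on the hyperbolic set is unchanged, and there $A=\tau\sqrt{\rho/\beta}\,I-N$. So the full
symbol of $\Lambda_T$ is $-i\tau\sqrt{\rho\beta}\,I$, and the symbol of $R$ depends on the lower
medium only through $\rho\beta$. Strict ellipticity is therefore needed.
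\end{rem}

\section{Boundary determination and proof of Theorems \ref{t:DN} and \ref{t:pw}}\label{s:bd}

We now read the symbol $\Lambda$ at imaginary frequencies from the DN map. Put
\[
 Q_\kappa v=e^{-\kappa t}Q(e^{\kappa t}v)=\rho\kappa^2v-\operatorname{div}(C\nabla v).
\]
We use normal coordinates in which the medium under study occupies $z\ge0$.

\begin{lemma}\label{l:layer}
Fix $s>0$, $\eta\in\R^{d-1}$, and a smooth vector function $\varphi(y)$ with compact support in
the coordinate patch. There are smooth functions $v_h$ on $z\geq 0$, $0<h\le1$, supported in any
prescribed neighborhood of $\operatorname{supp}\varphi\times\{0\}$, with the following
properties. Each derivative of $v_h$ is bounded by a power of $1/h$, and
\[
 v_h|_{z=0}=e^{iy\cdot\eta/h}\varphi,\qquad Q_{s/h}v_h=O(h^\infty)\ \text{ in }C^\infty .
\]
On any open set where $\varphi$ is constant, the quantity $\sigma_h$ associated with $v_h$ as in
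Section \ref{s:R} satisfies, locally uniformly,
\begin{equation}\label{e:trac}
 e^{-iy\cdot\eta/h}\sigma_h|_{z=0}\sim-\sum_{j\ge0}h^{j-1}\lambda_{1-j}(y,0,is,\eta)\varphi .
\end{equation}
\end{lemma}

The proof is in Appendix \ref{s:app}.

\begin{lemma}\label{l:conclude}
Let two media be given in $z\ge0$. Suppose that $\sigma_h-\tilde\sigma_h=O(h^\infty)$ in
$H^{-1/2}$ at $z=0$, for all $s,\eta,\varphi$. Then the media agree to infinite order at $z=0$.
\end{lemma}

\begin{proof}
Test against $e^{-iy\cdot\eta/h}\psi(y)$, with $\psi$ supported in an open set where $\varphi$ is
constant. By \eqref{e:trac}, $\lambda_{1-j}=\tilde\lambda_{1-j}$ at $z=0$ for all $j$ and all
covectors $(is,\eta)$. These covectors form a determining set, by Proposition \ref{p:key}.
Lemma \ref{l:zero} gives $\mm=\tilde\mm$ at $z=0$. Then \eqref{e:lamk} gives $v_k=0$ successively
for $k=1,2,\dots$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:DN}]
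Work in a coordinate patch of $\Sigma$, with $\nu$ the inward normal. Choose $t_1\in(0,T_0)$ and
$\chi\in C_c^\infty(0,T_0)$ equal to one near $t_1$, and put
\[
 u_h^{\rm app}=\chi(t)e^{s(t-t_1)/h}v_h .
\]
Its Dirichlet data $f_h$ do not depend on the medium. On $[0,t_1]\times\overline\Omega$ we have
$Qu_h^{\rm app}=O(h^\infty)$ in $C^\infty$, because the terms containing derivatives of $\chi$ are
exponentially small there.

Let $u_h$ be the exact solution with data $f_h$. The difference $u_h-u_h^{\rm app}$ has zero
Dirichlet data and vanishes near $t=0$. G\aa rding's inequality gives the usual energy estimates
for this difference and its time derivatives, and elliptic regularity controls its space
derivatives. Hence it is $O(h^\infty)$ in $C^1([0,t_1]\times\overline\Omega)$. It follows that
\[
 (\mathcal Df_h)(t_1)=-J^{-1}\sigma_h|_{z=0}+O(h^\infty).
\]
The same holds for the second medium, so Lemma \ref{l:conclude} applies. The last assertion of
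the theorem follows by analytic continuation.
\end{proof}

To pass from the boundary to a piecewise analytic interior we follow the strategy of Kohn and
Vogelius \cite{KV}, which was adapted to elasticity in \cite{CHN,HNZ2}.

\begin{proof}[Proof of Theorem \ref{t:pw}]
Solutions and tractions are understood weakly. By strong convexity and Korn's inequality,
$Q_\kappa:H_0^1(\Omega)\to H^{-1}(\Omega)$ is coercive uniformly in $\kappa>0$. Its norm is
$O(1+\kappa^2)$. For Dirichlet data $\chi(t)\varphi(x)$ with $0\le\chi\in C_c^\infty(0,\infty)$,
the solution of \eqref{e:wave} and its time derivatives stay bounded in $H^1$, by conservation of
energy. Taking Laplace transforms, we find that $Q_\kappa$ and $\tilde Q_\kappa$ have the same
local DN map on $\Sigma$ for every $\kappa>0$.

Apply Lemma \ref{l:layer} at $\Sigma$, with $\kappa=s/h$. The exact solution with the boundary
values of $v_h$ differs from $v_h$ by $O(h^\infty)$ in $H^1$. So its traction differs from that of
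$v_h$ by $O(h^\infty)$ in $H^{-1/2}$. By Lemma \ref{l:conclude} and analyticity, the media agree
on $\Omega_1$.

Let $b\ge2$, and suppose that the media agree on $\Omega_1,\dots,\Omega_{b-1}$. Let $G$ be the open
set formed by these pieces and the faces $F_2,\dots,F_{b-1}$, and put $F=F_b$. We use the
following form of unique continuation. If $w\in H^1(\Omega)$ solves $Q_\kappa w=0$ in $G$ and has
zero Cauchy data on $\Sigma$, then $w=0$ in $G$. Indeed, suppose that $w$ vanishes on one side of
a face in $G$. Near the face it then solves the elliptic system whose coefficients are the
analytic extensions of those on the other side. So it is analytic there, and it vanishes on the
whole adjacent piece. The argument starts at $\Sigma$, across which we extend $w$ by zero.

For $\varphi\in C_c^\infty(\Sigma)$, let $u_\varphi$ and $\tilde u_\varphi$ solve the two
homogeneous equations with Dirichlet data $\varphi$. By unique continuation they agree in $G$, and
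hence on $F$. For $g\in C_c^\infty(F)$, let $w=Q_\kappa^{-1}(g\delta_F)$ and
$\tilde w=\tilde Q_\kappa^{-1}(g\delta_F)$, where $\delta_F$ is surface measure. By Green's formula,
the traction of $w$ on $\Sigma$, paired with $\varphi$, equals $-\int_Fg\cdot u_\varphi$. The same
holds for $\tilde w$. So $w$ and $\tilde w$ have the same Cauchy data on $\Sigma$, and unique
continuation gives
\begin{equation}\label{e:single}
 Q_\kappa^{-1}(g\delta_F)=\tilde Q_\kappa^{-1}(g\delta_F)\quad\text{on }F .
\end{equation}

Now apply Lemma \ref{l:layer} to both media on the side $\Omega_b$ of $F$. This gives $v_h$ and
$\tilde v_h$ with a common trace $f_h$. On the other side of $F$ the media agree. Extend both
functions to that side by the function with trace $f_h$ which Lemma \ref{l:layer} provides there.
With $\kappa=s/h$, we obtain
\[
 Q_\kappa v_h=g_h\delta_F+O(h^\infty),\qquad
 \tilde Q_\kappa\tilde v_h=\tilde g_h\delta_F+O(h^\infty)\qquad\text{in }H^{-1}(\Omega),
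\]
where $g_h$ and $\tilde g_h$ come from the jumps of the tractions. In particular
$g_h-\tilde g_h=-J^{-1}(\sigma_h-\tilde\sigma_h)|_{z=0}$, computed on the side $\Omega_b$, and this
is bounded by a power of $1/h$.

By \eqref{e:single}, both $\tilde Q_\kappa^{-1}(g_h\delta_F)$ and
$\tilde Q_\kappa^{-1}(\tilde g_h\delta_F)$ have trace $f_h+O(h^\infty)$ in $L^2_{\rm loc}(F)$. So
their difference $w_h$ has trace $O(h^\infty)$. Coercivity gives
\[
 \|w_h\|_{H^1}^2\le c\,\Big|\int_F(g_h-\tilde g_h)\cdot\overline{w_h}\Big|=O(h^\infty).
\]
Hence $(g_h-\tilde g_h)\delta_F=\tilde Q_\kappa w_h=O(h^\infty)$ in $H^{-1}(\Omega)$, that is,
$g_h-\tilde g_h=O(h^\infty)$ in $H^{-1/2}$. By Lemma \ref{l:conclude} and analyticity, the media
agree on $\Omega_b$. Induction on $b$ completes the proof.
\end{proof}

\appendix
\section{Proofs of Lemmas \ref{l:Z} and \ref{l:layer}}\label{s:app}

The facts in Lemma \ref{l:Z} are essentially classical; compare \cite{LB,GLR,Ha}. We prove them
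in the form used above.

\begin{proof}[Proof of Lemma \ref{l:Z}]
\emph{The set $\cE$.}
For real $\zeta$ the matrix $L(\zeta)$ is invertible. Indeed, either
$\tau^2\notin[0,\infty)$, or $\tau=0$ and $\xi+\zeta\nu\ne0$. So the $2d$-dimensional space of
solutions of $L(-i\p_z)u=0$ is the direct sum of the solutions that decay as $z\to+\infty$ and
those that decay as $z\to-\infty$.

Suppose that a solution of either kind has $u(0)=0$. Restrict it to the half line on which it
decays and extend it by zero. Integration by parts and Plancherel's theorem give
\[
 \int\hat u(\zeta)^*C(\xi+\zeta\nu,\xi+\zeta\nu)\hat u(\zeta)\,d\zeta
 =\rho\tau^2\int|\hat u(\zeta)|^2\,d\zeta ,
\]
which forces $u=0$. So $u\mapsto u(0)$ is injective on both subspaces, and both have dimension $d$.
The Cauchy data $(u,-i\p_zu)(0)$ of the first subspace thus form the graph of a matrix $A$.
This graph is the spectral subspace of the companion matrix of $L$ for the downgoing roots.
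Hence $u=e^{izA}u(0)$, and $A$ has the stated eigenvalues.

For $\tau=is$ and $u=e^{izA}f$, integration by parts gives
\[
 f^*Zf=\int_0^\infty\Big((u'+iNu)^*M(u'+iNu)+u^*(P+\rho s^2)u\Big)\,dz\in\R .
\]
So $Z$ is Hermitian. At $\xi=0$ we have $A=is\rho^{1/2}M^{-1/2}$, which proves (ii).

If $Z(0,\xi)\nu=0$, then $A\nu=-N\nu=-\xi$, so the graph of $A$ contains the nonzero real vector
$(\nu,-\xi)$. At $\tau=0$ the companion matrix is real. Complex conjugation therefore maps the
graph of $A$ onto the complementary spectral subspace, and the graph contains no nonzero real
vector. This proves (iii).

\smallskip
\emph{The set $\cH$.}
Write $L(\zeta_0+\mu)=M\mu^2+G\mu-H$, where $G=2\zeta_0M+MN+N^TM$ and $H=-L(\zeta_0)>0$. Put
\[
 \mathcal C=\begin{pmatrix}0&I\\WH&-WG\end{pmatrix},\qquad
 \mathcal F=\begin{pmatrix}G&M\\M&0\end{pmatrix},\qquad\text{so that}\quad
 \mathcal F\mathcal C=\begin{pmatrix}H&0\\0&M\end{pmatrix}>0 .
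\]
The companion matrix $\mathcal C$ is invertible, and it is self-adjoint for the inner product
given by $\mathcal F\mathcal C$. So its eigenvalues are real and nonzero. The form $\mathcal F$ is
positive definite on its positive spectral subspace and negative definite on its negative one.
Since this form vanishes on vectors $(0,f)$, both subspaces project injectively to the first
component. They therefore have dimension $d$, and they are the graphs of real matrices
$A-\zeta_0$ and $A^\uparrow-\zeta_0$. For real $f$, the value of the form $\mathcal F$ on
$(f,(A-\zeta_0)f)$ is $2f^TM(A+N)f=2f^T(iZ)f$, and similarly for $A^\uparrow$. This gives the signs
in (iv).

\smallskip
\emph{Regularity.}
Homogeneity follows by scaling. Near a point of $\cE\cup\cH$ the two groups of roots stay apart.
Their Riesz projections are holomorphic in $(\tau,\xi)$ and smooth in the other parameters, and
their ranges remain graphs. It remains to check that, near a point of $\cH$, the continuation of
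the downgoing group lies in the upper half plane when $\Im\tau>0$ and $\xi$ is real.

Let $\zeta_0+\mu$ be a root in this group, with unit null vector $f$. Then $a\mu^2+b\mu=c$, where
$a=f^*Mf>0$, $b=f^*Gf\in\R$ and $c=f^*Hf$. We have $\Im c=\rho\Im(\tau^2)>0$. Taking imaginary
parts and using $a\mu+b=c/\mu$, we get
\[
 \big(a\Re\mu+\Re(c/\mu)\big)\Im\mu=\Im c>0 .
\]
Close to the given point, both $\mu$ and $c$ are close to a fixed compact subset of $(0,\infty)$.
The bracket is then positive, so $\Im\mu>0$. This proves (i) and the smoothness in (iv).
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:layer}]
To a formal symbol $a\sim\sum_ja_{m-j}$ associate
\[
 a^h=\sum_{j,\gamma}\frac{h^{j+|\gamma|-m}}{\gamma!}\,
 (\p_\eta^\gamma a_{m-j})(y,z,is,\eta)\,D_y^\gamma .
\]
This is a formal Laurent series in $h$ whose coefficients are differential operators in $y$.
By Leibniz' rule, $a\mapsto a^h$ respects products. On differential operators it is conjugation by
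$e^{(st+iy\cdot\eta)/h}$, acting on amplitudes independent of $t$.

Put $z=hr$ and expand all coefficients in Taylor series at $z=0$. We solve
\[
 \p_rU=-h(W\Lambda+\bN)^hU,\qquad U|_{r=0}=\varphi,
\]
for a formal series $U=\sum_{j\ge0}h^jU_j(y,r)$. With $A_0=A(y,0,is,\eta)$, the coefficient of $h^j$
expresses $(\p_r-iA_0)U_j$ as a finite linear combination of $y$ derivatives of
$U_0,\dots,U_{j-1}$, with coefficients smooth in $y$ and polynomial in $r$. The spectrum of $A_0$
lies in the upper half plane. By Duhamel's formula, each $U_j$ and all its derivatives therefore
decay exponentially in $r$. Each $U_j$ is supported over $\operatorname{supp}\varphi$.

By \eqref{e:Ric}, the pair $(U,-\Lambda^hU)$ solves the conjugated system \eqref{e:sys} as a formal
series. Let $U_h$ be a Borel sum of $U$ in the smooth functions that decay rapidly in $r$, chosen
with $U_h|_{r=0}=\varphi$. Set
\[
 v_h=\chi_0(z)\,e^{iy\cdot\eta/h}\,U_h(y,z/h),
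\]
where $\chi_0$ is a cutoff equal to one near $0$. Since $z^l=h^lr^l$ and the profiles decay
rapidly, the Taylor remainders and the cutoff contribute errors of arbitrarily high order in $h$.
Thus $Q_{s/h}v_h=O(h^\infty)$ in $C^\infty$, and
$e^{-iy\cdot\eta/h}\sigma_h|_{z=0}\sim-\Lambda^h\varphi$. Where $\varphi$ is constant, only the
terms with $\gamma=0$ remain. This is \eqref{e:trac}.
\end{proof}

\end{document}
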